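# Superdiffusivity of self-repelling chains with finite variance in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the discrete-time version of Edwards' model in $\mathbb R^2$ and $\mathbb R^3$: a random walk penalized by a short-range repulsive potential, which may be a hard core. We prove that there is a universal $\kappa>0$ with the following property. If the step density has finite variance and is at least a multiple of $|x|^{-d-2-\kappa}$ at infinity, then the chain of length $n$ has diameter larger than $n^{1/2+\kappa}$, except with probability $e^{-n^\kappa}$. We also obtain a superdiffusive bound for the mean-square displacement. The strength of the repulsion is arbitrary.

## 1. Introduction and statement of the main theorems

Edwards [9] described a polymer of length $T$ by the probability measure $\mathbb Q_T$ whose formal density with respect to Wiener measure is proportional to
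$$\exp\Big(-\beta\int_0^T\!\!\int_0^T\delta(X_s-X_u)\,ds\,du\Big).\tag{1}$$

In dimension one, the polymer is ballistic and satisfies a central limit theorem [15], and Najnudel [18] has constructed the limit of $\mathbb Q_T$ as $T\to\infty$.

In dimensions two and three, the measures were defined by Varadhan [23] and Westwater [24] (see also [5]). As recalled in [18], the size of the polymer should be of order $T^\nu$, with $\nu=3/4$ for $d=2$ and $\nu\approx0.588$ for $d=3$. The basic qualitative content of this prediction is $\nu>1/2$: a local repulsion makes the chain swell by a power of its length.

This inequality is also a long-standing problem for discrete models. The self-avoiding walk on $\mathbb Z^d$ is diffusive for $d\ge5$ [12] and sub-ballistic for $d\geq 2$ [8, 2]. In low dimensions, even a diffusive lower bound is listed as open in [3]. The diameter is trivially at least of order $n^{1/d}$, and Madras [17] proved that the mean-square displacement is at least of order $n^{4/(3d)}$. A recent preprint [19] obtains the diameter exponent $3/4$ on the honeycomb lattice. For long-range steps, there are perturbative results above the upper critical dimension [13] and slightly below it [22]. We know of no superdiffusive bound in dimension three for a walk with finite variance and short-range repulsion.

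In this article we prove such a bound, in dimensions two and three, for a class of step distributions with polynomial tails.

Let $d\in\{2,3\}$, and let $p$ be a bounded symmetric probability density on $\mathbb R^d$ with finite second moment. Let $V:\mathbb R^d\to[0,\infty]$ be measurable and even, with $V(x)\ge\beta>0$ for $|x|\le1$ and $V(x)=0$ for $|x|>r_0$. If $\mathbb P_n$ is the law of the random walk $(X_0=0,X_1,\dots,X_n)$ with step density $p$, the analogue of (1) is
$$\mathbb Q_n=\frac{e^{-H_n}}{Z_n}\cdot\mathbb P_n,\qquad H_n=\sum_{0\le s<t\le n}V(X_t-X_s),\qquad Z_n=\mathbb P_n[e^{-H_n}].$$
When $V$ is infinite on a ball and zero elsewhere, this is the self-avoiding chain of hard spheres. We consider the condition
$$\liminf_{|x|\to\infty}|x|^{d+2+\kappa}p(x)>0.\tag{$\mathrm T_\kappa$}$$

**Theorem 1.1.** *There is a universal constant $\kappa>0$ such that, for every $V$ as above, every $p$ satisfying $(\mathrm T_\kappa)$, and all $n$ large enough,*
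$$\mathbb Q_n\big(\operatorname{diam}\{X_0,\dots,X_n\}\le n^{1/2+\kappa}\big)\le e^{-n^\kappa}.$$

**Theorem 1.2.** *Under the same assumptions, for all $n$ large enough,*
$$\max_{k\le n}\mathbb Q_k[|X_k|^2]\ge n^{1+\kappa}.$$
*In particular, if $\mathbb Q_n[|X_n|^2]=n^{2\nu+o(1)}$, then $\nu>1/2$.*

*Remark.* The theorems apply to $p(x)\propto(1+|x|)^{-d-\alpha}$ for $2<\alpha\le2+\kappa$. Without the repulsion, such a walk converges to Brownian motion on the scale $\sqrt n$. According to Sak's criterion [21], the penalized walk should have the same exponents as Edwards' model. We do not treat bounded or Gaussian steps, nor the measure (1) itself, and $\kappa$ is not explicit.

The theorems follow from two propositions, for which we need some notation. Set $Z_n(R)=Z_n\,\mathbb Q_n(\operatorname{diam}\le R)$. One has $Z_{n+m}\le Z_nZ_m$, and $Z_n\geq c^n$ by considering steps whose first coordinate exceeds $r_0$. Hence $z_c=\lim Z_n^{-1/n}$ belongs to $[1,\infty)$, and $z_c^nZ_n\ge1$.

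For a stationary sequence $(\xi_i)_{i\in\mathbb Z}$ in $\mathbb R^d$, we define $X$ by $X_0=0$ and $X_t-X_{t-1}=\xi_t$. We write
$$\xi(s,t]=(\xi_{s+1},\dots,\xi_t),\qquad \Pi_t=(\dots,\xi_{t-1},\xi_t),\qquad \Phi_t=(\xi_{t+1},\xi_{t+2},\dots).$$
These are lists of steps: when $s$ or $t$ is random, they do not record its value. Mutual information is denoted by $I$, and differential entropy by $h$.

**Proposition 1.3.** *Assume $(\mathrm T_\kappa)$ with $\kappa\le1$. The following holds with $C$ depending only on $p$, $V$ and $\kappa$.*

*(i) For $R\ge1$, $\sum_{n\ge0}z_c^nZ_n(R)\le CR^{2+\kappa}$. Moreover, $z_c^nZ_n\le C(n+1)^3$.*

*(ii) Let $n$ be large, $2\le N\le n$, $\sqrt n\le R\le n^6$ and $Z_n(R)>0$. There is a stationary sequence, with one-step density $f$, such that*
$$I(\Pi_0;\Phi_0)+\beta\sum_{t=1}^N(t-1)\mathbb P(|X_t|\le1)\le\log Z_N(6R)-\frac N{n+1}\log Z_n(R)+\frac{CN\log n}n,\tag{2}$$
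$$\mathbb E[\log^+f(\xi_1)+\log^+|\xi_1|]\le C-\frac2n\log Z_n(R).\tag{3}$$
*For $1\le t\le N$, one has $|X_t|\le6R$, and there is an event $E$ of probability at least $1-N/n$ such that*
$$\mathbb E[|X_t|^2\mathbf 1_E]\le\frac4n\sum_{i\le n}\mathbb Q_n\big[|X_i|^2\,\big|\operatorname{diam}\le R\big].\tag{4}$$

**Proposition 1.4.** *There are universal constants $\varepsilon>0$ and $N_0$ with the following property. Let $d\in\{2,3\}$ and $N\ge N_0$, and let a stationary sequence in $\mathbb R^d$, with one-step density $f$, satisfy:*

- *(a) $I(\Pi_0;\Phi_0)\le\varepsilon\log N$;*
- *(b) $\mathbb E[\log^+f(\xi_1)+\log^+|\xi_1|]\le\varepsilon\log N$;*
- *(c) $\mathbb E[\log^+(|X_t|/\sqrt N)]\le\varepsilon\log N$ for $1\le t\le N$.*

*Then $\sum_{t=1}^Nt\,\mathbb P(|X_t|\le1)\ge N^\varepsilon$.*

Proposition 1.3 says that a polymer of nearly diffusive size would have very little memory. Proposition 1.4, which is the main part of the work, says that a nearly diffusive path with little memory cannot avoid itself.

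The concatenation argument for Proposition 1.3 is in the tradition of [11]. The use of long jumps to bound a susceptibility has a counterpart in long-range percolation [16]. For Proposition 1.4, we select a scale by an entropy pigeonhole argument, as in [14], and by a variant of Pliss's lemma [20]. The analytic results we need are stated in Section 4.

Section 2 deduces the theorems from the propositions, and Section 3 proves Proposition 1.3. In Section 4 we find scales at which the displacement is conditionally Gaussian. Section 5 contains estimates on the smaller scales, which are used in Section 6 to finish the proof of Proposition 1.4. Section 7 states a conjecture.

## 2. Proof of Theorems 1.1 and 1.2 by assuming Propositions 1.3 and 1.4

Take $\kappa=\min(\varepsilon/20,1/100)$. It suffices to show that, if one of the theorems fails, there are arbitrarily large $N$ for which (b) and (c) hold and the right-hand side of (2) is at most $20\kappa\log N$. Indeed, (a) then holds too, and $\sum_{t\le N}t\,\mathbb P(|X_t|\le1)=O(\log N)$, which contradicts Proposition 1.4.

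**Proof of Theorem 1.1.** Let $R=n^{1/2+\kappa}$. If the theorem fails, then $Z_n(R)\ge z_c^{-n}e^{-n^\kappa}$ for infinitely many $n$. By Proposition 1.3(i), some $N\in[n^{1-\kappa},2n^{1-\kappa}]$ satisfies
$$z_c^NZ_N(6R)\le CR^{2+\kappa}n^{\kappa-1}\le n^{4\kappa}.$$
The right-hand side of (2) is then at most $4\kappa\log n+3$. The right-hand side of (3) is bounded, and (c) follows from $|X_t|\le6R$. ∎

**Proof of Theorem 1.2.** Suppose that $n$ is large and that $\mathbb Q_k[|X_k|^2]\le n^{1+\kappa}$ for all $k\le n$. Let $R=n^6$ and
$$\Xi_k=\sum_{i=0}^{k-1}Z_iZ_{k-1-i}/Z_k.$$
Proposition 1.3(i) gives $\Xi_k\le Cn^7$. The $\mathbb Q_k$-probability of having a step longer than $n^5$ is at most $Cn^{-10}\Xi_k$. Hence $Z_k(R)\ge Z_k/2$ for all $k\le n$.

Join two paths of diameter at most $R$ by a step whose first coordinate exceeds $3R$. The two paths do not interact, the endpoint is at distance at least $R$, and the joining step can be recovered. Therefore $\mathbb Q_k[|X_k|^2]\ge cR^{-\kappa}\Xi_k$, and
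$$\Xi_k\le Cn^{1+7\kappa}\qquad(k\le n).\tag{5}$$

Set $u_k=\log Z_k-\frac{k+1}{n+1}\log Z_n$, $s_k=\sum_{i<k}u_i$ and $D=9\kappa\log n$. By (5) and Jensen's inequality, $2s_k/k-u_k\le D$ for $n^{1-\kappa}\le k\le n$. This gives $s_n\le nD/2$ and
$$\frac{s_k}{k(k+1)}\le\frac{s_{k+1}+D}{(k+1)(k+2)}.$$
By downward induction, $s_k\le kD$ in this range. Moreover, the bounds $1\le z_c^iZ_i\le C(i+1)^3$ give $u_i\ge-1$ for $i\le3n^{1-\kappa}$. Taking $k=2\lceil n^{1-\kappa}\rceil$, we find $N\in[k/2,k)$ with $u_N\le2D+1$. For this $N$, the right-hand side of (2) is at most $u_N+o(1)\le20\kappa\log N$. The right-hand side of (3) is again bounded.

Finally, dropping the interactions across the step $i+1$ gives
$$\mathbb Q_n[|X_i|^2]\le \frac{Z_iZ_{n-1-i}}{Z_n}\,\mathbb Q_i[|X_i|^2]\qquad(i<n).$$
By (5), the right-hand side of (4) is thus at most $Cn^{1+8\kappa}$. Jensen's inequality on $E$, and the bound $|X_t|\le6R$ off $E$, prove (c). ∎

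## 3. Proof of Proposition 1.3

Let $R$ be large. Call a step a *separator* if its first coordinate exceeds $3R$ and its length is at most $4R$. The set of separators has $p$-probability $q\ge cR^{-2-\kappa}$. If any number of paths of diameter at most $R$ are joined by separators, they do not interact, and they can be recovered from the resulting path.

*(i)* For $z<z_c$, let $\chi=\sum_nz^nZ_n(R)$. The preceding observation gives
$$\sum_{k\ge0}\chi^{k+1}(zq)^k\le\sum_nz^nZ_n<\infty.$$
Hence $zq\chi<1$, and the first bound follows as $z\uparrow z_c$.

Given two paths of length $n$, the joining steps which make them interact lie in $(n+1)^2$ balls of radius $r_0$. These balls cover at most half of the annulus $\{C(n+1)\le|x|\le2C(n+1)\}$ if $C$ is large. Hence $Z_{2n+1}\ge c(n+1)^{-3}Z_n^2$. The numbers $x_n=cz_c^nZ_n/(8(n+1)^3)$ satisfy $x_{2n+1}\ge x_n^2$ and $x_n^{1/n}\to1$. They are therefore at most one.

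*(ii)* Concatenate independent paths with law $\mathbb Q_n(\cdot\mid\operatorname{diam}\le R)$, joined by independent steps with law $p$ conditioned to be separators. Choosing the origin of time uniformly in a period of length $n+1$ gives a stationary sequence. Any $N$ consecutive steps form a path of diameter at most $6R$. Inequality (4) holds with $E$ the event that $\xi(0,t]$ contains no separator.

Let $K(\ell)$ be the relative entropy of $\xi(0,\ell]$ with respect to $p^{\otimes\ell}$, and let $F(\ell)=K(\ell)+\mathbb E[H_\ell]$. By stationarity, both terms are convex in $\ell$. For one period, the sum of the relative entropy and the mean energy is $-\log(qZ_n(R))$. Since mixing over the origin does not increase relative entropy,
$$F(\ell)-F(\ell-1)\le\lim_{j\to\infty}\frac{F(j)}j\le-\frac{\log(qZ_n(R))}{n+1}.\tag{6}$$
The Gibbs variational principle gives $F(N)\ge-\log Z_N(6R)$. Hence the right-hand side of (2) is an upper bound for
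$$N(F(N)-F(N-1))-F(N)=\big\{N(K(N)-K(N-1))-K(N)\big\}+\sum_{t=1}^N(t-1)\mathbb E[V(X_t)].$$

Now replace the sequence by the stationary Markov chain of order $N-1$ with the same law of $\xi(0,N]$. For this chain, $K$ is affine on $[N-1,\infty)$. Thus $I(\Pi_0;\Phi_0)=\lim_\ell(K(2\ell)-2K(\ell))$ equals the term in braces, which proves (2).

Finally, the entropy inequality gives
$$\mathbb E[\log^+f(\xi_1)]\le K(1)+1+\log^+\|p\|_\infty,\qquad\mathbb E[\log^+|\xi_1|]\le K(1)+\log\int(1+|x|)p(x)\,dx.$$
Together with (6) for $\ell=1$, this proves (3). ∎

## 4. Proof of Proposition 1.4 (first part)

Suppose that the proposition is false. Then there is a sequence of counterexamples, in a fixed dimension, with $N\to\infty$ and $\varepsilon\to0$. All limits below refer to this sequence. Set $L=\log N$. Increasing $\varepsilon$, we may assume $\varepsilon\ge1/L$, and we set $\vartheta=\varepsilon^{1/3}$.

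We fix a large integer $K$, whose value is chosen in Section 6. The constants $c,C>0$ do not depend on $N$. A constant is called *absolute* if it depends neither on $K$ nor on the sequence. By (a) and (b), the differential entropies of all displacements considered below are finite.

We call a random variable $\Lambda$ a *log-ratio* if $\mathbb E[e^{-\Lambda}]\le1$. Its negative part then has an exponential tail. Since $e^{-x}-1+x\ge(x^-)^2/2$, one also has
$$\mathbb E|\Lambda|\le\mathbb E\Lambda+3\sqrt{\mathbb E\Lambda}.\tag{7}$$

We use three known results.

- **Sharp Young inequality** [4]. If $f_1,f_2,f_3$ are probability densities, $c_i\in(0,1)$ and $\sum c_i=2$, then
$$\iint f_1(x)^{c_1}f_2(y)^{c_2}f_3(x+y)^{c_3}\,dx\,dy\le\prod_i\big((1-c_i)^{1-c_i}c_i^{-c_i}\big)^{d/2}.$$
- **Christ's theorem** [7]. The nonnegative maximizers of $\|f_1*f_2\|_2/(\|f_1\|_{4/3}\|f_2\|_{4/3})$ are the pairs of Gaussian functions with the same covariance. Along a normalized maximizing sequence, the $L^{4/3}$ distance to the set of maximizers tends to zero.
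- **Entropy power inequality.** If the three entropies are finite, then $2h(f_1*f_2)\ge h(f_1)+h(f_2)+d\log2$. Equality holds only for Gaussian densities with the same covariance. See [10, Theorem 1.3] for this statement without moment assumptions.

We need a version of the last inequality for weakly dependent variables. Part (i) below is a form of the known duality between Young's inequality and entropy [6, 1]. For independent variables, $L^1$ stability is proved in [10].

**Lemma 4.1.** *Let $\zeta_1$, $\zeta_2$ and $\zeta_3=\zeta_1+\zeta_2$ be random vectors of $\mathbb R^d$ with finite entropies, and assume $\iota=I(\zeta_1;\zeta_2)<\infty$. Set*
$$\Delta=h(\zeta_3)-\tfrac12h(\zeta_1,\zeta_2)-\tfrac d2\log2.$$

*(i) One has $\Delta\ge-3(\iota+\sqrt\iota)$.*

*(ii) If $\iota\to0$ and $\Delta^+\to0$ along a sequence of such pairs, then the laws of $\zeta_1$ and $\zeta_2$ are within $o(1)$, in total variation, of two Gaussian laws with the same covariance.*

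**Proof.** Let $f_i$ be the density of $\zeta_i$. Take $c_1=c_2=1-\theta/2$ and $c_3=\theta$ in Young's inequality. The logarithm of the constant is
$$d\Big(-\frac\theta2\log2+\frac{1-\theta}2\log(1-\theta)-\big(1-\tfrac\theta2\big)\log\big(1-\tfrac\theta2\big)\Big)\le-\frac{d\theta}2\log2+\frac{d\theta^2}2.$$
By Jensen's inequality, it bounds $h(\zeta_1,\zeta_2)-\sum c_ih(\zeta_i)$ from above. Hence $\Delta\ge-\iota/\theta-d\theta/2$. Letting $\theta\to\min(1,\sqrt\iota)$ proves (i).

For (ii), it is enough to argue along a subsequence. Let $A_i=-\log f_i(\zeta_i)$, and let $\Lambda$ be the log-density of $(\zeta_1,\zeta_2)$ with respect to $f_1\otimes f_2$. The variables $\Lambda$, $A_3-A_1+\Lambda$ and $A_3-A_2+\Lambda$ are log-ratios. The first has mean $\iota$, and the means of the other two add up to $d\log2+2\Delta+\iota$. By (7), the differences $A_i-A_j$ are bounded in $L^1$. By Pinsker's inequality, $A_1$ and $A_2$ are asymptotically independent. After a common dilation of the $\zeta_i$, all three $A_i$ are therefore tight.

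By this tightness and Helly's theorem, we may assume that the symmetric decreasing rearrangements $f_i^*$ converge in $L^1$ to densities $F_i$. We may also assume that $(A_1,A_2,A_3)$ converges in law. The limit of $A_i$ has the law of $-\log F_i$ under $F_i$. By Fatou's lemma, the differences of the limits are integrable. The first two limits being independent, all three are integrable. Fatou's lemma also gives
$$2h(F_3)\le h(F_1)+h(F_2)+d\log2.\tag{8}$$
Since $\|f_3-f_1*f_2\|_1\to0$, Riesz's rearrangement inequality and Jensen's inequality give, for $s>0$,
$$\int(F_3-s)^+\le\int(F_1*F_2-s)^+\le\int(F_1-s)^+.$$
Integrating the differences against $ds/s$ yields $h(F_1)\le h(F_1*F_2)\le h(F_3)$. The last inequality is strict unless $F_1*F_2$ and $F_3$ are equimeasurable. By (8) and the entropy power inequality, $F_1$ and $F_2$ are the same Gaussian density $F$, and $\|F_3\|_2=\|F*F\|_2$.

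Let $\tilde f_i=\min(f_i,\|F\|_\infty)$ for $i=1,2$. Then $\|f_i-\tilde f_i\|_1\to0$, $\tilde f_i^*\to F$ in $L^{4/3}$, and $\liminf\|\tilde f_1*\tilde f_2\|_2\ge\|F*F\|_2$. By Christ's theorem, the $\tilde f_i$ are close in $L^{4/3}$ to Gaussian functions with a common covariance, whose rearrangements tend to $F$. After volume-preserving affine maps with the same linear part, both $\tilde f_i$ thus converge to $F$ in $L^{4/3}$. Scheffé's lemma gives convergence in $L^1$. ∎

We now define random times, independent of the path. Let $\tau_0=1$, and set
$$m_k=\mathbb E\tau_k,\qquad b_k=\lceil\vartheta m_k\rceil,\qquad a_k=\lceil m_k/\vartheta^2\rceil.$$
Let $M_{k+1}$ be the power of two in $[Km_k,2Km_k)$, and define
$$\tau_{k+1}=\tau_k+b_k+\tau_k'+U_{k+1}.$$
Here $\tau'_k$ is a copy of $\tau_k$. The variable $U_{k+1}$ is uniform on $\{1,\dots,M_{k+1}\}$ with probability $\vartheta$, and zero otherwise. Both are independent of each other and of all earlier variables. The shifts $U_k$ will serve to exclude a drift.

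By induction,
$$2m_k\le m_{k+1}\le(2+C\vartheta)m_k+1,\qquad\tau_k\le2m_k/\vartheta,\qquad\operatorname{Var}\tau_k\le C\vartheta m_k^2.\tag{9}$$
Let $k_*$ be the last index with $m_k\le\vartheta^3N$. Then $L-C\vartheta L\le k_*\log2\le L$. For $k\le k_*$, the quantities $\tau_k+2b_k$, $b_{k+1}$ and $4M_k$ are at most $a_k$, and $a_k\le N/2$.

The function $\mathcal I(t)=I(\Pi_0;\xi(0,t])+I(\xi(-t,0];\Phi_0)$ is nondecreasing and at most $2\varepsilon L$. Set $J_k=\mathcal I(a_k)-\mathcal I(b_k)$. By the chain rule, for $b_k\le s\le t\le a_k$,
$$I\big(\Pi_0;\xi(s,t]\,\big|\,\xi(0,s]\big)\le J_k,\qquad I\big(\xi(-t,-s];\Phi_0\,\big|\,\xi(-s,0]\big)\le J_k.\tag{10}$$
Each integer belongs to at most $C\log(1/\vartheta)$ intervals $[b_k,a_k)$. Hence $\sum J_k\le C\vartheta^2L$, and
$$\sum_{k\le k_*}\big(J_k+\sqrt{J_k}\big)\le C\vartheta L.\tag{11}$$

For given $k$, omit the index from $\tau_k,\tau'_k,b_k$ and put
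$$\sigma=\tau+b+\tau',\quad B=\xi(\tau,\tau+b],\quad B'=\xi(\sigma,\sigma+b],\quad\zeta_1=X_\tau,\quad\zeta_2=X_\sigma-X_{\tau+b}.$$
Let $\mathcal G$ be generated by $(\Pi_0,B,B')$. Let $\Delta_k$ be the quantity $\Delta$ of Lemma 4.1 for the conditional law of $(\zeta_1,\zeta_2)$ given $\mathcal G$. By (10),
$$I\big((\Pi_0,\zeta_1);(\zeta_2,B')\,\big|\,B\big)\le J_k,\qquad\text{and so}\qquad I(\zeta_1;\zeta_2\mid\mathcal G)\le J_k.\tag{12}$$
Finally, let $v_k=I\big(U_k;(\Pi_0,X_\tau,B)\big)$.

**Lemma 4.2.** *One has $\sum_{k<k_*}(\mathbb E\Delta_k^++v_{k+1})\le C\vartheta L$.*

**Proof.** For a bounded positive time $T$ independent of the path, set
$$G(T,b)=h\big(X_T\,\big|\,\Pi_0,\xi(T,T+b]\big)-I\big(\Pi_0;\xi(T,T+b]\big).$$
This is minus the relative entropy of $(\Pi_0,X_T,\xi(T,T+b])$ with respect to a fixed measure: the product of the law of $\Pi_0$, Lebesgue measure, and the law of $\xi(0,b]$. We pass from $g_k=G(\tau_k,b_k)$ to $g_{k+1}$ in three steps.

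*Doubling.* Let $h_0=h(\zeta_1\mid\Pi_0,B)$. By (12), $h(\zeta_1\mid\mathcal G)\ge h_0-J_k$. By stationarity,
$$h(\zeta_2\mid\zeta_1,\mathcal G)\ge h(\zeta_2\mid\tau,\Pi_{\tau+b},B')=h_0,\qquad I(\Pi_0;B')\le I(\Pi_{\tau+b};B')=I(\Pi_0;B).$$
Since $h(X_\sigma\mid\Pi_0,B')\ge h(\zeta_1+\zeta_2\mid\mathcal G)$, we obtain
$$G(\sigma,b_k)\ge g_k+\tfrac d2\log2+\mathbb E\Delta_k-J_k.$$

*Increasing $b$.* By the chain rule and (10), $G(\sigma,b_{k+1})\ge G(\sigma,b_k)-J_k$.

*Shifting.* For a fixed $u\ge0$, conditioning on $\Pi_u$ shows that $G(u+\sigma,b_{k+1})\ge G(\sigma,b_{k+1})$. The formula for the relative entropy of a mixture then gives $g_{k+1}\ge G(\sigma,b_{k+1})+v_{k+1}$.

By (a) and (b), $g_0\ge-3\varepsilon L$. By (c),
$$g_{k_*}\le h(X_{\tau_{k_*}})\le\tfrac d2L+C\varepsilon L.\tag{13}$$
We sum the increments. By Lemma 4.1(i) and (12), $\mathbb E\Delta_k^-\le3(J_k+\sqrt{J_k})$, so (11) finishes the proof. ∎

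Call $k=k(N)<k_*$ *regular* if $k\ge cL$ and $J_k+\mathbb E\Delta_k^++v_k\le C\vartheta$. For such $k$, write $a=a_k$, $M=M_k$, $m=\lfloor m_k\rfloor$ and $B_0=\xi(-b,0]$. Note that $m\ge N^c$, that $M$ is of order $m$, and that $\tau/m\to1$ in probability.

For random covariance matrices, $\Gamma\approx\Gamma'$ means that the total variation distance between $\mathcal N(0,\Gamma)$ and $\mathcal N(0,\Gamma')$ tends to zero in probability. The eigenvalues of $\Gamma^{-1}\Gamma'$ then tend to one.

**Proposition 4.3.** *If $k$ is regular, there are measurable functions $\mu$ and $\Sigma$ such that the following holds, with $\Sigma_t=\Sigma(\xi(t,t+b])$.*

*(i) The total variation distance between the law of $X_\tau$ given $(\Pi_0,\xi(\tau,\tau+a])$ and $\mathcal N(\mu(B_0,B),\Sigma_\tau)$ tends to zero in probability. Moreover, $\Sigma_\tau\approx\Sigma_{-b}$.*

*(ii) $\Sigma_t\approx\Sigma_0$, uniformly over deterministic $t$ with $|t|\le3M$.*

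*(iii) If $T$ is uniform on $\{m+1,\dots,m+M\}$ and independent of the path, then $\Sigma_T^{-1/2}\big(X_T-\mu(B_0,\xi(T,T+b])\big)$ is tight.*

*(iv) With probability tending to one, all eigenvalues of $\Sigma_0$ are at least $m^{-0.02}$.*

**Proof.** *(i)* Let $\mathcal L(B_0,B)$ be the law of $X_\tau$ given $(B_0,B)$. Two applications of (10) give
$$I\big(X_\tau;(\Pi_0,\xi(\tau,\tau+a])\,\big|\,B_0,B\big)\le2J_k.$$
By Pinsker's inequality, the conditional law in (i) is close to $\mathcal L(B_0,B)$. For the same reason, the laws of $\zeta_1$ and $\zeta_2$ given $\mathcal G$ are close to $\mathcal L(B_0,B)$ and $\mathcal L(B,B')$ respectively.

Lemma 4.1(ii) and (12) now show that $\mathcal L$ is close to a Gaussian law $\mathcal N(\mu,\Gamma)$, with $\Gamma(B_0,B)\approx\Gamma(B,B')$. Choosing the parameters in a countable dense set makes them measurable.

By (12), $B_0$ and $B'$ are asymptotically independent given $B$. Two conditionally independent variables which are close in probability are both close to a function of the conditioning variable. Hence there is a function $\Sigma$ with
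$$\Gamma(B_0,B)\approx\Sigma(B)\approx\Gamma(B,B').$$
Since $(B,B')$ has the law of $(B_0,B)$, also $\Gamma(B_0,B)\approx\Sigma(B_0)$. This proves (i).

*(ii) and (iii).* Let $P$ be the law of $(\Pi_0,X_\tau,B)$, and $P'$ its law given $U_k\ne0$. By convexity, the relative entropy of $P'$ with respect to $P$ is at most $v_k/\vartheta\le C$. Hence events of $P$-probability $o(1)$ have $P'$-probability $o(1)$. By (9), the law of $\tau$ given $U_k\neq0$ is within $o(1)$ of the law of $T$. Therefore (i) implies both (iii) and $\Sigma_T\approx\Sigma_{-b}$.

The mean distance between $\mathcal N(0,\Sigma_0)$ and $\mathcal N(0,\Sigma_t)$ is an even, subadditive function of $t$. We have shown that it is $o(1)$ at all but $o(M)$ points of an interval of length $M$. Every $t$ with $|t|\le M/2$ is a difference of two such points, and (ii) follows.

*(iv)* Condition on $\tau$ and on all steps except $\xi_1$. By (a), (b) and (7), the conditional density at $\xi_1$ and the length $|\xi_1|$ are both at most $N^{o(1)}$, with probability tending to one. Hence $X_\tau$ has probability $o(1)$ of lying in any slab of width $2m^{-0.01}$ determined by $(B_0,B)$. By (i), this excludes a small eigenvalue of $\Sigma_\tau$, which has the law of $\Sigma_0$. ∎

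## 5. Some estimates

To produce intersections at distance one, we need upper bounds on conditional densities at all scales below $m$. We also have to deal with the mean $\mu$ in Proposition 4.3, which may be much larger than the fluctuations. For this purpose we will put weights on the times at which the path looks locally alike, so that $\mu$ takes the same value at all these times.

Let $P^-$ and $P^+$ be the laws of $\Pi_0$ and $\Phi_0$. Let $\gamma_j$ be the density of the triple
$$(\Pi_{-\tau_j},\ X_0-X_{-\tau_j},\ \Phi_0)$$
with respect to $P^-\otimes dx\otimes P^+$. For a given integer $a$, let $\rho_j$ be the conditional density of $X_0-X_{-\tau_j}$ given $(\Pi_{-\tau_j},\xi(0,a])$. The same letters denote the values of these densities at the random triple.

The density $\gamma_0$ exists by (a) and (b). For $j\le k$, the triple of rank $k$ is obtained from the triple $(\pi,x,\phi)$ of rank $j$ by deleting the last $\tau_k-\tau_j$ steps of $\pi$ and adding their sum to $x$. This operation preserves the reference measure, and $\tau_k-\tau_j$ is independent of the triple of rank $j$. Hence all the $\gamma_j$ exist, and
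$$\mathbb E\Big[\frac{\gamma_k}{\gamma_j}\Big]\le1,\qquad\mathbb E\Big[\frac{\rho_j}{\rho_k}\,\frac{\gamma_k}{\gamma_j}\Big]\le1.\tag{14}$$
For the second inequality, integrate $\rho_j\gamma_k/\rho_k$ against the reference measure, starting with the steps of $\phi$ after time $a$. This turns $\gamma_k/\rho_k$ into the density of $(\Pi_{-\tau_k},\xi(0,a])$, which does not involve $x$. Then integrate $\rho_j$ in $x$.

Set $S_k=\log\gamma_k+1.6\,k\log2$ and $\mathcal R_k=\{S_k\ge\max(0,S_0,\dots,S_{k-1})\}$. The next lemma is the essential use of $d\le3$.

**Lemma 5.1.** *There is an absolute $c_0>0$ such that $\mathbb P(\mathcal R_k)\ge c_0$ for at least $c_0k_*$ values of $k\le k_*$.*

**Proof.** By (a), (b) and (7), $\mathbb ES_0^+=o(L)$. By (13), $\mathbb E\log\gamma_{k_*}\ge-h(X_{\tau_{k_*}})\ge-(1.5+o(1))L$, so $\mathbb ES_{k_*}\ge(0.1-o(1))L$. Moreover,
$$S_{k_*}-S_0^+\le\sum_{k=1}^{k_*}(S_k-S_{k-1})^+\mathbf 1_{\mathcal R_k}.$$
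By (14), $\mathbb E[e^{S_k-S_{k-1}}]\le4$. The Cauchy–Schwarz inequality gives $\sum_k\sqrt{8\,\mathbb P(\mathcal R_k)}\ge(0.1-o(1))L$, which proves the lemma. ∎

For $1\le r\le\infty$, let $q_t^r$ be the density, with respect to $P^-$, of the conditional law of $\Pi_t$ given $\xi(t,t+r]$. Given the path, let $\widetilde\Pi$ have density $q_0^\infty$.

Let $D_0=\{0\}\subset D_1\subset\cdots$ be intervals of $2^i$ integers, each obtained by extending the previous one to the left or to the right, according to an independent fair coin. Let $\bar q_i$ be the average of $q_t^\infty$ over $t\in D_i$. Let $\mathcal D_i$ be generated by the steps, indexed from the left end of $D_i$, and by the later coins. By stationarity, the position of $0$ in $D_i$ is uniform given $\mathcal D_i$. Hence $\widetilde\Pi$ has density $\bar q_i$ given $\mathcal D_i$.

From now on, $\delta=0.01$.

**Lemma 5.2.** *For all but $o(L)$ integers $l\le2L$, one has $\mathbb E[\log(\bar q_l/\bar q_{l+1})(\widetilde\Pi)]=o(1)$ and, with probability $1-o(1)$,*
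$$\frac{q_0^{2^l}}{q_0^{2^i}}(\widetilde\Pi)\le2^{\delta(l-i)/2},\qquad\frac{\bar q_i}{\bar q_l}(\widetilde\Pi)\le2^{\delta(l-i)/2}\qquad\text{for all }i\le l.\tag{15}$$

**Proof.** The variables $\alpha_i=\log(q_0^{2^{i+1}}/q_0^{2^i})(\widetilde\Pi)$ and $\alpha_i'=\log(\bar q_i/\bar q_{i+1})(\widetilde\Pi)$ are log-ratios. For each family, the sum of the means telescopes and is at most $I(\Pi_0;\Phi_0)$. By (7), the sum $\sum_{i\le2L}(|\alpha_i|+|\alpha'_i|)$ has mean $o(L)$. By the Hardy–Littlewood maximal inequality on $\mathbb Z$, the number of $l$ violating (15) is at most a constant times this sum. Markov's inequality concludes. ∎

The map $k\mapsto\log_2M_k$ is injective. By (11) and Lemmas 4.2, 5.1 and 5.2, we can therefore **fix a regular $k$ such that $\mathbb P(\mathcal R_k)\ge c_0$ and $l=\log_2M$ satisfies the conclusion of Lemma 5.2.** We use the notation of Proposition 4.3, and take $a=a_k$ in the definition of $\rho_j$. We write $\rho_j^t$ for $\rho_j$ computed with $t$ as the origin of time.

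Let $W=\{-m-M,\dots,-m-1\}$. For $y\in(\mathbb R^d)^b$, let $w_t^r(y)$ be the conditional density of $\xi(t-b,t]$ at $y$, given $\xi(t,t+r]$. Set
$$w_t=w_t^M,\qquad w_*=\frac1M\sum_{t\in W+M}w_t,\qquad\mathcal E=\Sigma_0^{1/2}\{|x|\le1\},\qquad\eta=m^{-0.01}.$$
We write $|\mathcal E|$ for the volume of the ellipsoid $\mathcal E$.

Let $A$ and $A'$ be large constants. For $r\ge m^{0.02}$, let $j(r)$ be the largest $j\le k$ with $Am_k2^{-0.99(k-j)}\le r$. It is nonnegative because $2^k=m^{1-o(1)}$. We say that $t\in W$ is *good for $y$* if the following conditions hold.

- **(G1)** $X_0-X_t\in\mu(y,\xi(0,b])+A'\mathcal E$, the ellipsoid $\mathcal E$ contains the ball of radius $\eta$, and $|\mathcal E|\le m^{1.7}$.
- **(G2)** For all powers of two $1\le r\le R\le M$,
$$w_t(y)\le A(M/r)^\delta w_t^r(y),\qquad\sum_{|s-t|\le9R}w_s^r(y)\le AR\,(M/r)^\delta w_*(y).$$
- **(G3)** For all powers of two $r\in[m^{0.02},M]$, one has $\tau_{j(r)}\le r$ and $\rho^t_{j(r)}\le A'(M/r)^{1.8}/|\mathcal E|$.

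**Proposition 5.3.** *One can choose an absolute constant $A$, and a constant $A'$, such that for large $N$,*
$$\frac1M\sum_{t\in W}\int\mathbb E\big[w_t(y)\mathbf 1_{t\text{ is good for }y}\big]\,dy\ge\frac{c_0}2.$$

**Proof.** Let $S$ be uniform on $W$ and independent of all previous variables. Given these variables and $S$, let $\widetilde\Pi$ now have density $q_S^\infty$, and let $Y$ consist of its last $b$ steps. Then $Y$ has density $w_S^\infty$. The second inequality of (10) gives $\mathbb E\|w_t^\infty-w_t\|_1\to0$. It is therefore enough to show that $S$ is good for $Y$ with probability at least $3c_0/4$.

Take $S$ as the origin of time in the definitions of $\gamma_j$, $\rho_j$ and $\mathcal R_k$. Lemma 5.2 applies with $D_i$ the dyadic subinterval of $W$ of length $2^i$ containing $S$.

*Condition (G2).* Let $\hat w$ be the average of $w_t^\infty$ over $W$. The expectation in Lemma 5.2 is the mean Jensen–Shannon divergence between the averages of $q_t^\infty$ over $W$ and over $W+M$. Hence $\mathbb E\|\hat w-w_*\|_1\to0$. Since $Y$ has density $\hat w$ given the path, $\hat w(Y)\le2w_*(Y)$ with probability tending to one.

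For $r\le R=2^i\le M$, let $u_{r,R}$ be the average of $w_s^r$ over the $19R$ times within distance $9R$ of $D_i$. The variables
$$\frac{w_S}{w_S^r}(Y)\,\frac{q_S^r}{q_S^M}(\widetilde\Pi)\qquad\text{and}\qquad\frac{u_{r,R}}{\hat w}(Y)\,\frac{\bar q_l}{\bar q_i}(\widetilde\Pi)$$
have mean at most one. To see this, condition on $\xi(S,S+M]$ and on $\mathcal D_i$ respectively. The second factor changes the density of $Y$ to $w_S^r$, respectively $\hat w$, and the numerators $w_S$ and $u_{r,R}$ are probability densities.

By Markov's inequality and a union bound, all these variables are at most $(A/38)(M/r)^{\delta/2}$, except with probability at most $C_0/A$, where $C_0$ is absolute. Together with (15), this gives (G2).

*Condition (G3).* We have $\mathbb E\tau_j\le m_k2^{j-k}$. By (14) and a union bound, except with probability at most $C_0/A$,
$$\tau_j\le Am_k2^{-0.99(k-j)},\qquad\frac{\rho_j}{\rho_k}\,\frac{\gamma_k}{\gamma_j}\le A2^{0.1(k-j)}\qquad\text{for all }j\le k.$$
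On $\mathcal R_k$, this implies $\rho_j\le A2^{1.7(k-j)}\rho_k$. By Proposition 4.3(i) and (ii), $\rho_k\le C/|\mathcal E|$ with probability tending to one. Since $2^{k-j(r)}\le C(M/r)^{1/0.99}$, we obtain (G3) for $A'$ large.

*Condition (G1).* Given $S$, the pair $(Y,\Phi_S)$ has the law of $(\xi(S-b,S],\Phi_S)$. By Proposition 4.3(iii), the first requirement fails with probability at most $c_0/10$ if $A'$ is large. The second follows from Proposition 4.3(iv).

For the third, $\log(\gamma_k/\rho_k)$ is a log-ratio. By the chain rule, its mean is at most $I((\Pi_{-\tau},X_{-\tau});\Phi_0)\le\varepsilon L$. Hence on $\mathcal R_k$, outside an event of probability $o(1)$,
$$|\mathcal E|\le C/\rho_k\le N^{o(1)}/\gamma_k\le m^{1.6+o(1)}.$$

Altogether, $S$ is good with probability at least $c_0-2C_0/A-c_0/10-o(1)$. We take $A=20C_0/c_0$. ∎

## 6. Proof of Proposition 1.4 (second part)

Enlarge the probability space by a variable $y$ which has density $w_*$, given the path and the random times. Define a random measure on $W$ by
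$$\lambda(t)=\frac{w_t(y)}{Mw_*(y)}\mathbf 1_{t\text{ is good for }y}.$$
Proposition 5.3 gives $\mathbb E\lambda(W)\ge c_0/2$. By (G2) with $r=R$, every interval $D$ of $R$ integers, where $R\le M$ is a power of two, satisfies
$$\lambda(D)\le A^2(R/M)^{1-2\delta}.\tag{16}$$

We use a second moment argument, based on the quantity
$$\Theta=\lambda^{\otimes4}\big\{(t_1,t_2,t_3,t_4):|X_{t_1}-X_{t_2}+X_{t_3}-X_{t_4}|\le2\eta\big\}.$$

**Lemma 6.1.** *One has $\mathbb E[|\mathcal E|\,\Theta]\le C\eta^d$.*

**Proof.** Up to a constant factor, we may assume $t_1\le t_2\le t_3\le t_4$, with a fixed assignment of two plus signs and two minus signs. Let $g=\max(t_2-t_1,t_4-t_3)$. By (16), the quadruples with $g<8m^{0.02}$ have mass at most $Cm^{-1.9}$. Since $|\mathcal E|\le m^{1.7}$ whenever $\lambda\ne0$, they contribute at most $C\eta^d$.

Now fix a power of two $r\ge m^{0.02}$, and consider the quadruples with $4r\le g<8r$. Let $t=t_2$ if $g=t_2-t_1$, and $t=t_4$ otherwise; the two cases are treated separately in the same way. Fix $t$ and $y$, and write $\tau^\circ=\tau_{j(r)}$. If $t$ is good, then $\tau^\circ\le r$, so $(t-\tau^\circ,t]$ lies in the first or the last gap of the quadruple. The displacement $\zeta=X_t-X_{t-\tau^\circ}$ thus has coefficient $\pm1$ in the signed sum. We will integrate over $\zeta$, conditionally on
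$$\mathcal O=\sigma\big(\Pi_{t-\tau^\circ},\xi(t,t+a]\big).$$
Note that $\mathcal E$, $w_t(y)$ and $w_*(y)$ are $\mathcal O$-measurable.

Give the label $x\in[0,M]$ to the time $t+x$, and the label $x\in[-M,-r]$ to the time $t-\tau^\circ+x$. If the time $s$ has label $x$, put $\omega_x=w_s^r(y)/(Mw_*(y))$. Each $\omega_x$ is $\mathcal O$-measurable. Set $\theta=A(M/r)^\delta/M$. Let $\mathcal T$ be the set of triples of labels $(x,x',x'')$ such that $|x|\le8r$, $|x'-x''|\le8r$, and
$$\sum_{|z|\le8r}\omega_z\le\theta r,\qquad\sum_{|z-x'|\le8r}\omega_z\le\theta r,\qquad\sum_z\omega_z\le\theta M.$$
The set $\mathcal T$ is $\mathcal O$-measurable, and
$$\sum_{\mathcal T}\omega_x\omega_{x'}\omega_{x''}\le\theta^3r^2M.$$

Suppose that all four times are good. By (G2), the labels of the three times other than $t$ form a triple of $\mathcal T$, where $x$ labels the other end of the gap ending at $t$. Also by (G2), the $\lambda$-weight of each of them is at most $A(M/r)^\delta$ times its $\omega$-weight.

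For fixed labels, the constraint in $\Theta$ places $\zeta$ in an $\mathcal O$-measurable ball of radius $2\eta$. By (G3), the conditional density of $\zeta$ at its actual value is at most $A'(M/r)^{1.8}/|\mathcal E|$. The conditional probability that both events occur is at most $C\eta^d(M/r)^{1.8}/|\mathcal E|$.

The contribution of the scale $r$ to $\mathbb E[|\mathcal E|\Theta]$ is therefore at most
$$C\eta^d(M/r)^{1.8+3\delta}\,\theta^3r^2M\cdot\frac1M\sum_{t\in W}\int\mathbb E[w_t(y)]\,dy\le C\eta^d(r/M)^{0.2-6\delta}.$$
Since $6\delta<0.2$, we can sum over $r$. ∎

We now choose $K\geq24$ such that $A^2(24/K)^{1-2\delta}\le c_0/16$. This is possible because $A$ and $c_0$ are absolute. Since $M\ge Km/3$, (16) shows that every interval of $4m$ integers has $\lambda$-mass at most $c_0/16$.

As $\lambda(W)\le A^2$, we have $\lambda(W)\ge c_0/4$ with probability at least $c$. On this event, consider the first multiple of $m$ at which the cumulative mass reaches $c_0/16$. It has a bounded number of possible values. By Lemma 6.1, there is thus a deterministic $t_0\in W$ such that the event
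$$\mathcal A=\Big\{\lambda(-\infty,t_0]\ge\frac{c_0}{16},\quad\lambda(t_0+2m,\infty)\ge\frac{c_0}{16},\quad|\mathcal E|\,\Theta\le C\eta^d\Big\}$$
has probability at least $c$.

On $\mathcal A$, consider the function
$$\varphi(v)=\eta^{-d}\sum_{s\le t_0,\ t>t_0+2m}\lambda(s)\lambda(t)\mathbf 1_{|X_t-X_s-v|\le\eta}.$$
By (G1), it is supported in $(2A'+1)\mathcal E$. Moreover, $\int\varphi\ge c$ and $\int\varphi^2\le C\eta^{-d}\Theta\le C/|\mathcal E|$. By the Cauchy–Schwarz inequality, the set $\mathcal V=\{\varphi\ge c'/|\mathcal E|\}$ has volume at least $c|\mathcal E|$, if $c'$ is small enough.

By (16), each atom of $\lambda$ is at most $A^2M^{-1+2\delta}$. Hence, for $v\in\mathcal V$, the number of nonzero terms in $\varphi(v)$ is at least
$$c\,\eta^d|\mathcal E|^{-1}M^{2-4\delta}\ge m^{0.2}.$$
Thus many translates of the second part of the path intersect the first part heavily. It remains to show that the actual position is one of them with positive probability.

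Let $\hat\tau$ be a new independent copy of $\tau_k$, and set
$$t_1=t_0+\hat\tau,\qquad\zeta=X_{t_1}-X_{t_0},\qquad\mathcal O=\sigma\big(\Pi_{t_0},\xi(t_1,t_1+a]\big).$$
Let $\Omega$ be the set of $z\in\mathbb R^d$ for which at least $m^{0.2}$ pairs $(i,j)\in\{0,\dots,M\}^2$ satisfy
$$\big|(X_{t_0}-X_{t_0-i})+z+(X_{t_1+j}-X_{t_1})\big|\le1.$$
This set is $\mathcal O$-measurable. On $\mathcal A\cap\{\hat\tau\le2m\}$, it contains $\zeta-\mathcal V$. Therefore, with probability at least $c$,
$$|\Omega\cap(\zeta+C\mathcal E)|\ge c|\mathcal E|.\tag{17}$$

By Proposition 4.3(i) and (ii), the law of $\zeta$ given $\mathcal O$ is close in total variation to an $\mathcal O$-measurable Gaussian law $\mathcal N$, with covariance $\Sigma_{t_1}\approx\Sigma_{t_0-b}\approx\Sigma_0$. In particular, the distance from $\zeta$ to the mean of $\mathcal N$, in the norm with unit ball $\mathcal E$, is tight. By (17), $\mathcal N(\Omega)\ge c$ with probability at least $c$. Consequently,
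$$\mathbb P(\zeta\in\Omega)=\mathbb E[\mathcal N(\Omega)]+o(1)\ge c.$$

If $\zeta\in\Omega$, there are at least $m^{0.2}$ pairs $s\le t_0<t$ with $t-s\le N$ and $|X_t-X_s|\le1$. By stationarity, the mean number of such pairs is $\sum_{t=1}^Nt\,\mathbb P(|X_t|\le1)$. This sum is therefore at least $cm^{0.2}$. Since $m\ge N^c$ and $\varepsilon\to0$, it eventually exceeds $N^\varepsilon$. This contradicts the choice of the counterexamples, and Proposition 1.4 is proved. ∎

## 7. A conjecture about lighter tails

Proposition 1.4 makes no use of $(\mathrm T_\kappa)$. The tail condition serves only to join two chains at a controlled cost, however deeply their endpoints are buried. Its main consequence is the first bound of Proposition 1.3(i). We expect this bound to hold without long steps.

**Conjecture.** *Let $d\in\{2,3\}$, and let $p$ be Gaussian. Then*
$$\sum_{n\ge0}z_c^nZ_n(R)\le R^{2+o(1)}\qquad(R\to\infty),$$
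*and the conclusions of Theorems 1.1 and 1.2 hold. Their continuous-time analogues hold for the measure (1).*
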